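# Optimal Rates in the Nonparametric Random Coefficients Logit Model: An Analytic Continuation Approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how accurately the random coefficients logit model can be estimated without parametric assumptions, when covariates and coefficients are bounded. The population average of a function of the coefficients is estimable at a polynomial rate if and only if the function is real analytic. With one random coefficient, or with more choices per person than random coefficients, we find the minimax exponent of every such average. It measures how far the function continues into the complex region where the logit denominator has no zero. Under product supports, we also find the exponent of mean willingness to pay for every panel length. It equals half of a Brownian hitting probability and is strictly below one half. The fixed grid estimator of Fox, Kim, Ryan and Bajari (2011) attains all these exponents without tuning. For the distribution function itself, that estimator converges no faster than a power of $1/\log N$. In contrast, the elastic net estimator of Heiss, Hetzenecker and Osterhaus (2019) converges polynomially when the density is analytic, with the optimal exponent in the two settings above.

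## 1 Introduction

Researchers estimate random coefficient models to learn how tastes vary, and to compute willingness to pay, counterfactual market shares and welfare effects. Fox, Kim, Ryan and Bajari (2012) show that the taste distribution in the logit model is nonparametrically identified. The corresponding statistical question is how fast these objects can be learned, and by which estimator.

The estimator of Fox, Kim, Ryan and Bajari (2011), FKRB for short, fits probability weights on a grid by least squares. Heiss, Hetzenecker and Osterhaus (2019) add a ridge penalty and argue that the resulting elastic net is more accurate. Their error bounds refer to the best grid approximation and depend on a minimal eigenvalue of the design matrix. They leave open what the best possible rate is, and whether either estimator reaches it.

Our first contribution is a sharp theory for averages $\int\psi\,dF_0$. The logit denominator is positive for real coefficients but has complex zeros. We show that the position of these zeros, relative to the singularities of $\psi$, determines the minimax exponent. The formula holds for every $\psi$ if there is one random coefficient, or if each person makes more choices than there are random coefficients. In the remaining cases it is an upper bound on the exponent, and we still characterize the averages that have a polynomial rate.

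Our second contribution concerns mean willingness to pay. Under product supports, its minimax rate is $N^{-\gamma/2+o(1)}$ in cross-sections and panels alike. Here $\gamma\in(0,1)$ is the probability that planar Brownian motion, started at zero, hits a zero of the logit denominator before it hits the interval of possible price coefficients.

Our third contribution is a comparison of the two estimators. For averages, the penalty is unnecessary. For the distribution function of an analytic density, it turns a logarithmic rate into a polynomial one.

Earlier work on this model does not give these exponents. Fox, Kim and Yang (2016) prove consistency and upper bounds for fixed grid estimators. Escanciano (2023) shows that features such as quantiles are irregularly identified. Kong, Osterhaus and Pen (2026) construct confidence intervals for averages under the best grid approximation. Li, Zhang and Bing (2026) obtain nearly parametric rates for binary choice probabilities. Gautier and Kitamura (2013) and Gaillac and Gautier (2022) derive rates in other random coefficient models. Exact power laws are known for one-dimensional analytic extrapolation (Demanet and Townsend, 2019; Brown and Grabovsky, 2024), and Polyanskiy and Wu (2019) obtain minimax rates for certain functionals of mixtures by complex analysis.

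Section 2 introduces the model and the estimators. Section 3 states the general results, and Section 4 applies them to willingness to pay and counterfactuals. Section 5 concludes. All proofs are in the Appendix.

## 2 Fixed Grid Estimators

### 2.1 Random Coefficients Logit Model

A menu $x=(x_1,\dots,x_J)\in\mathbb R^{JK}$ lists the $K$ attributes of $J$ alternatives. There is also an outside option with $x_0=0$. A person with coefficients $\beta$ chooses $j\in\{0,\dots,J\}$ with probability

$$g_j(x,\beta)=\frac{\exp(x_j^\top\beta)}{D(x,\beta)},\qquad D(x,\beta)=1+\sum_{l=1}^J\exp(x_l^\top\beta).$$

Person $i$ draws $\beta$ from $F_0$ and makes $T\ge1$ conditionally independent choices from menus $\mathbf x_i=(x^{i1},\dots,x^{iT})$. The case $T=1$ is the cross-section studied by Heiss et al. (2019).

Let $y_i$ be the vector of indicators of the choice sequences $(j_1,\dots,j_T)\neq(0,\dots,0)$. Let $G(\mathbf x_i,\beta)$ be the corresponding vector of probabilities $\prod_t g_{j_t}(x^{it},\beta)$. For a signed measure $\nu$, write

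$$P_\nu(\mathbf x)=\int G(\mathbf x,\beta)\,d\nu(\beta),$$

so that $\mathbb E[y_i\mid\mathbf x_i]=P_{F_0}(\mathbf x_i)$. We use the inner product $\langle h,k\rangle=\mathbb E[h(\mathbf x_i)^\top k(\mathbf x_i)]$ and its sample version $\langle\cdot,\cdot\rangle_N$, with norms $\|\cdot\|$ and $\|\cdot\|_N$.

### 2.2 FKRB and Elastic Net Estimators

Given grid points $\beta_{(1)},\dots,\beta_{(R)}$, the estimate $\hat F$ puts mass $\hat\theta_r$ on $\beta_{(r)}$, where

$$\hat\theta\in\operatorname*{arg\,min}_{\theta_r\ge0,\ \sum_r\theta_r=1}\ \Big\|y-\sum_{r}\theta_rG(\cdot,\beta_{(r)})\Big\|_N^2+\mu R\sum_r\theta_r^2. \tag{1}$$

This is the FKRB estimator if $\mu=0$ and the elastic net estimator if $\mu>0$. As in Kong et al. (2026), all $R$ weights are penalized. The factor $R$ makes $\mu$ comparable across grids.

## 3 Theoretical Analysis of the Estimators' Rates

We maintain the following assumption.

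**Assumption 1.**

1. $J\ge2$, and $F_0$ is concentrated on a known compact box $E=E_1\times\dots\times E_K$ with nonempty interior.
2. Menus lie in a compact convex set $X\subset\mathbb R^{JK}$ that has nonempty interior and contains $0$.
3. The $N$ persons are i.i.d. The menus are independent of the coefficients and have a density on $X^T$ that is bounded away from zero.
4. The grid consists of the midpoints of the $R=n^K$ cells obtained by cutting each side of $E$ into $n\ge\sqrt N$ equal parts.

The distribution $F_0$ may be discrete or continuous, and its support may be any closed subset of $E$. The zero menu may lie on the boundary of $X$, as it does in the simulations of Heiss et al. (2019).

### 3.1 Rates for Averages

Let $\psi:E\to\mathbb R$ be bounded, measurable and nonconstant. Its minimax risk and minimax exponent are

$$\mathcal R_N(\psi)=\inf_{\hat\tau}\sup_{F_0}\mathbb E\Big|\hat\tau-\int\psi\,dF_0\Big|,\qquad a(\psi)=\sup\{a:\mathcal R_N(\psi)=O(N^{-a})\}.$$

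The infimum runs over all estimators and the supremum over all distributions on $E$.

To describe $a(\psi)$, we allow complex coefficients and define

$$\Omega=\{\beta\in\mathbb C^K: D(x,\beta)\ne0\text{ for all }x\in X\}.$$

The relative extremal function of $E$ in $\Omega$ is

$$u(\beta)=\sup\{v(\beta): v\text{ plurisubharmonic on }\Omega,\ v\le1,\ v\le0\text{ on }E\}.$$

It measures the distance from $E$ on a scale from zero to one. For $K=1$, it is the harmonic function on $\Omega\setminus E$ with boundary values $0$ on $E$ and $1$ on $\partial\Omega$. The sets $\Omega_s=\{u<s\}$, $0<s\le1$, are open neighborhoods of $E$ that increase to $\Omega_1=\Omega$.

**Definition 1.** The *continuation level* $\ell(\psi)$ is the supremum of all $s\in(0,1]$ such that $\psi$ is the restriction of a holomorphic function on $\Omega_s$. It is zero if no such $s$ exists.

We call $\psi$ *real analytic* if it extends holomorphically to some complex neighborhood of $E$, and *entire* if it extends to $\mathbb C^K$. The exact formula uses one further condition.

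**Condition on Panel Length (CPL).** Either $K=1$, or $T\ge K+1$.

**Theorem 1.** *Suppose Assumption 1 holds.*

1. *Under CPL,*
$$a(\psi)=\ell(\psi)/2.$$
2. *For all $K$ and $T$, $a(\psi)\le\ell(\psi)/2$. Moreover, $a(\psi)>0$ if and only if $\psi$ is real analytic, and $a(\psi)=1/2$ if $\psi$ is entire.*
3. *For all $K$ and $T$, the estimator (1) with $0\le\mu\le1/(NR)$ satisfies*
$$\sup_{F_0}\mathbb E\Big|\int\psi\,d\hat F-\int\psi\,dF_0\Big|\le C(\log N)^{(K+1)/2}\,\mathcal R_N(\psi).$$

*Proof.* Appendix A.4.

A single FKRB fit is therefore optimal, up to a logarithmic factor, for every average. Every moment of the coefficients is estimable at rate $N^{-1/2+o(1)}$.

The reduction of minimax risk to a modulus of continuity follows Donoho and Liu (1991). The interpolation between $E$ and $\Omega$ is a version of the two-constants theorem of Zakharyuta (1974). The new step, in Lemmas 7 and 8, shows that choice probabilities control the average of *every* function holomorphic on $\Omega$, with an arbitrarily small loss in the exponent.

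The rates carry over to inference through a standard bias-aware construction (Donoho, 1994; Ignatiadis and Wager, 2022). Fix $\kappa\in(0,1)$. Using the menus only, choose a scalar $w_0$ and vectors $w=(w_1,\dots,w_N)$ that minimize, up to a factor of two, the convex criterion

$$H=\sup_{\beta\in E}\big|\psi(\beta)-w_0-\langle w,G(\cdot,\beta)\rangle_N\big|+\|w\|_N\sqrt{2\log(2/\kappa)/N}.$$

**Corollary 1.** *For every $N$ and $F_0$, the interval $w_0+\langle w,y\rangle_N\pm H$ covers $\int\psi\,dF_0$ with probability at least $1-\kappa$. With probability at least $1-1/N$, $H\le C(\log N)^{(K+1)/2}\mathcal R_N(\psi)$.*

*Proof.* Appendix A.4.

### 3.2 Rates for the Distribution Function

A family of densities on $E$ has *level $s$* if its members extend holomorphically to $\Omega_s$ and are uniformly bounded on each compact subset of $\Omega_s$.

**Theorem 2.** *Suppose Assumption 1 holds. Let $0<s\le1$, and let $\hat F$ be the elastic net estimator with $\mu=N^{-1/(1+s)}$.*

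1. *Under CPL, uniformly over any family of level $s$,*
$$\mathbb E\sup_\beta|\hat F(\beta)-F_0(\beta)|\le N^{-s/(2+2s)+o(1)}. \tag{2}$$
2. *There is a family of level $s$ on which no estimator has maximal expected error $O(N^{-a})$ with $a>s/(2+2s)$.*
3. *For all $K$ and $T$, (2) holds with $s=1$ if $F_0$ has an entire density. It holds for all sufficiently small $s>0$ if $F_0$ has a real analytic density.*

*Proof.* Appendix A.4.

No choice of grid allows the unpenalized estimator to match this.

**Theorem 3.** *Suppose parts 1–3 of Assumption 1 hold, and $F_0$ has a density bounded away from zero on some cube in $E$. There is $c>0$ such that, for any sequence of finite grids in $E$, the FKRB estimator satisfies*
$$\mathbb P\Big(\sup_\beta|\hat F(\beta)-F_0(\beta)|\ge c(\log N)^{-2K}\Big)\to1.$$

*Proof.* Appendix A.4.

Consider the second simulation design of Heiss et al. (2019), with their mixture of two bivariate normals truncated to the range of the grid. Its density is entire. On the grid of Assumption 1, the elastic net with $\mu=N^{-1/2}$ has error at most $N^{-1/4+o(1)}$. The error of the FKRB estimator is at least $c(\log N)^{-4}$.

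## 4 Application

Let $K\ge2$, let the first attribute be price, and suppose $0\notin E_1$. Willingness to pay for the second attribute is $\psi(\beta)=-\beta_2/\beta_1$.

We say that *supports are products* if $0\in E_2\times\dots\times E_K$ and $X=X_1\times X'$, where $X_1\subset\mathbb R^J$ is the set of price vectors. In this case, define

$$Z_1=\Big\{\zeta\in\mathbb C: 1+\sum_{j}e^{p_j\zeta}=0\text{ for some }p\in X_1\Big\}.$$

Let $\gamma$ be the probability that planar Brownian motion started at $0$ hits $Z_1$ before $E_1$.

**Theorem 4.** *Under Assumption 1, willingness to pay has $0<a(\psi)<1/2$. If supports are products, then for every $K\ge2$ and $T\ge1$,*
$$\mathcal R_N(\psi)=N^{-\gamma/2+o(1)}.$$

*Proof.* Appendix A.4.

Bounding the price coefficient away from zero thus does not restore the parametric rate. Under product supports, neither a longer panel of fixed length nor more variation in the other attributes changes the exponent.

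The loss can be large. Suppose $X_1=[0,\Delta]^J$ and $E_1=[-b_1,-b_0]$, with $\Delta b_0<\pi\le\Delta b_1$. For $|\zeta|<\pi/\Delta$, all terms of the denominator lie in one open half-plane, so this disc misses $Z_1$. The formula for the harmonic measure of a radial slit in a disc gives

$$\gamma\le\frac4\pi\arctan\sqrt{\Delta b_0/\pi}.$$

If $\Delta b_0=0.1$, no estimator has a worst-case rate as fast as $N^{-0.12}$.

**Corollary 2.** *Suppose Assumption 1 holds.*

1. *Let $\psi=g_j(x^*,\cdot)$ be a nonconstant market share at any menu $x^*\in\mathbb R^{JK}$, with any $K\ge1$ and any $E$. Let $\ell^*$ be the infimum of $u$ over the zeros of $D(x^*,\cdot)$ in $\Omega$, with $\ell^*=1$ if there are none. Under CPL, $\mathcal R_N(\psi)=N^{-\ell^*/2+o(1)}$.*
2. *Let $0\notin E_1$, and let $x',x''\in X$ be menus such that $D(x',\beta)\ne D(x'',\beta)$ for some real $\beta$ with $\beta_1=0$. Then the change in consumer surplus, $\psi=-\beta_1^{-1}[\log D(x',\beta)-\log D(x'',\beta)]$, has $0<a(\psi)<1/2$.*

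*Proof.* Appendix A.4.

## 5 Conclusion

The complex zeros of the logit denominator govern how fast averages of random coefficients can be learned. The FKRB estimator attains the optimal exponents for averages, whereas the ridge penalty is what allows a fixed grid estimator of the form (1) to recover an analytic distribution at a polynomial rate.

We do not know whether $a(\psi)=\ell(\psi)/2$ holds for every $\psi$ when $K\ge2$ and $T\le K$. Our results also do not cover unbounded supports, alternative-specific intercepts or a data-driven choice of $\mu$.

## Appendix: Proofs of Results in Sections 3 and 4

Constants $c,C>0$ may depend on the design and on objects fixed in a statement. They do not depend on $N$, on the measure $\nu$, or on the degree of an approximating polynomial. We write $\|\nu\|_1$ for total variation and $\mathcal M_0$ for the real measures on $E$ of total mass zero. A function $\varphi$ on $E$ is identified with the measure $\varphi\,d\beta$, and $\|\varphi\|_2$ is its $L^2(E)$ norm. We abbreviate plurisubharmonic to psh.

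We use five classical facts. In the first two, $A\subset\mathbb R^d$ is compact and convex with nonempty interior. For (F1)–(F3), see Klimek (1991) and Levenberg (2006).

**(F1) Bernstein–Walsh–Siciak.** For every complex neighborhood $U$ of $A$, there are a smaller neighborhood $U'$ and constants $c,C$ with the following property. For every $m$, any holomorphic $f$ on $U$ with $|f|\le M$ is within $CMe^{-cm}$ on $U'$ of a polynomial of degree at most $m$.

**(F2) Polynomial inequalities.** Polynomials $q$ of degree at most $m$ satisfy $\sup_A|\nabla q|\le Cm^2\sup_A|q|$. On any bounded subset of $\mathbb C^d$, $|q|\le C^{m+1}\|q\|_{L^2(A)}$. For each $\eta>0$, there is a complex neighborhood of $A$ on which $|q|\le Ce^{\eta m}\|q\|_{L^2(A)}$.

**(F3) Hartogs.** Let $v_k$ be psh functions on a domain, locally uniformly bounded above. The upper semicontinuous regularization of $\limsup v_k$ is psh or identically $-\infty$. If $\limsup v_k\le b$ on an open set, then $\limsup_k\sup_Lv_k\le b$ for every compact subset $L$ of that set.

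**(F4) Hörmander** (1990, Theorem 4.4.2). Let $V$ be bounded and pseudoconvex, let $\phi$ be psh on $V$, and let $\sigma$ be a $\bar\partial$-closed $(0,1)$-form with $\int_V|\sigma|^2e^{-\phi}<\infty$. Then $\bar\partial w=\sigma$ has a solution with $\int_V|w|^2e^{-\phi}\le C\int_V|\sigma|^2e^{-\phi}$, where $C$ depends only on $V$.

**(F5) Cauchy–Fantappiè** (Range, 1986, Section IV.3). Let $V\subset\mathbb C^K$ be a bounded domain with smooth boundary, let $\beta\in V$, and let $f$ be holomorphic near $\bar V$. If $W=\sum_kw_k\,d\zeta_k$ is smooth near $\partial V$ and $\sum_kw_k(\zeta)(\zeta_k-\beta_k)=1$ there, then
$$f(\beta)=(2\pi i)^{-K}\int_{\partial V}f\,W\wedge(\bar\partial W)^{K-1}.$$

### A.1 Proof of Probability Bounds

Let $\xi_i=y_i-P_{F_0}(\mathbf x_i)$ and $\delta_N=(\log N)^{(K+1)/2}N^{-1/2}$. Let $F^*$ put on each grid point the $F_0$-probability $\theta_r^*$ of its cell. The first lemma is a standard entropy argument; compare Li et al. (2026).

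**Lemma 1.** *With probability at least $1-1/N$, all $\nu\in\mathcal M_0$ with $\|\nu\|_1\le2$ satisfy*
$$\|P_\nu\|\le2\|P_\nu\|_N+C\delta_N,\qquad|\langle\xi,P_\nu\rangle_N|\le C\delta_N(\|P_\nu\|_N+\delta_N). \tag{A.1}$$
*On this event,*
$$c\|P_{\hat F-F_0}\|^2+\mu R|\hat\theta|^2\le C\delta_N^2+\mu R|\theta^*|^2. \tag{A.2}$$
*The constants do not depend on $F_0$.*

*Proof.* The functions $G(\mathbf x,\cdot)$ are holomorphic and uniformly bounded on a fixed neighborhood of $E$. Project them in $L^2(E)$ on polynomials of degree at most $m$. By (F1) and (F2), for some $m=O(\log N)$,
$$G(\mathbf x,\beta)=\sum_{|\alpha|\le m}a_\alpha(\mathbf x)\beta^\alpha+O(N^{-2})\quad\text{uniformly on }X^T\times E.$$
Let $\mathcal W$ be the span of the $a_\alpha$, so that $\dim\mathcal W\le\binom{m+K}{K}$.

The functions $P_\nu$ are uniformly bounded and lie within $O(N^{-2})$ of $\mathcal W$. Hence they have an $O(N^{-2})$-net in the supremum norm of log-cardinality $O(N\delta_N^2)$. For each $h$ in the net, apply Bernstein's inequality to $\|h\|_N^2$, and Hoeffding's inequality to $\langle\xi,h\rangle_N$ given the menus. A union bound gives (A.1).

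Put $\nu=\hat F-F_0$ and $\nu^*=F^*-F_0$. Optimality in (1) gives
$$\|P_\nu\|_N^2-2\langle\xi,P_\nu\rangle_N+\mu R|\hat\theta|^2\le\|P_{\nu^*}\|_N^2-2\langle\xi,P_{\nu^*}\rangle_N+\mu R|\theta^*|^2.$$
Since $\sup|P_{\nu^*}|\le C/n\le C\delta_N$, (A.2) follows from (A.1). ∎

Define the modulus of continuity
$$\omega(\varepsilon)=\sup\Big\{\int\psi\,d\nu:\ \nu\in\mathcal M_0,\ \|\nu\|_1\le1,\ \|P_\nu\|\le\varepsilon\Big\}.$$
It is nondecreasing, and $\omega(t\varepsilon)\le t\omega(\varepsilon)$ for $t\ge1$. Since $\psi$ is nonconstant, $\omega(\varepsilon)\ge c\varepsilon$ for $\varepsilon\le1$.

**Lemma 2.**

1. *$\mathcal R_N(\psi)\ge c\,\omega(N^{-1/2})$. If $\mu\le1/(NR)$, the maximal risk of $\int\psi\,d\hat F$ is at most $C\omega(\delta_N)$. In particular, $2a(\psi)=\sup\{s:\omega(\varepsilon)=O(\varepsilon^s)\}$.*
2. *For $0<\varepsilon\le1$, there is $f_\varepsilon$ holomorphic on $\Omega$ with $\sup_E|\psi-f_\varepsilon|\le2\omega(\varepsilon)$ and $\sup_L|f_\varepsilon|\le C_L\,\omega(\varepsilon)/\varepsilon$ for every compact $L\subset\Omega$.*

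*Proof.* Fix $\beta^\circ\in E$.

Part 1. Let $\nu=\nu_+-\nu_-$ be feasible for $\omega(N^{-1/2})$, and consider the distributions $\nu_\pm+(1-\|\nu\|_1/2)\delta_{\beta^\circ}$. All choice sequences have probability bounded away from zero. The Kullback–Leibler divergence between the two sample laws is therefore at most $CN\|P_\nu\|^2\le C$. Le Cam's two-point bound gives the lower bound. By (A.2), the risk of $\int\psi\,d\hat F$ is at most $2\omega(C\delta_N)+C/N\le C\omega(\delta_N)$.

Part 2. Give $\mathcal M_0\times L^2$ the norm $\max(\|\nu\|_1,\|k\|/\varepsilon)$. On the subspace of pairs $(\nu,P_\nu)$, the functional $\int\psi\,d\nu$ has norm $\omega(\varepsilon)$. A Hahn–Banach extension yields $h\in L^2$ with
$$\|h\|\le\omega(\varepsilon)/\varepsilon,\qquad\Big|\int\psi\,d\nu-\langle h,P_\nu\rangle\Big|\le\omega(\varepsilon)\|\nu\|_1 .$$
Take $\nu=\delta_\beta-\delta_{\beta^\circ}$ and $f_\varepsilon(\beta)=\psi(\beta^\circ)+\langle h,G(\cdot,\beta)-G(\cdot,\beta^\circ)\rangle$. ∎

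### A.2 Proof of Continuation Bounds

**Lemma 3.** *Let $A$ and $U$ be as in (F1), and let $0<\eta<1$. There is a complex neighborhood of $A$ on which $|f|\le CM^\eta\|f\|_{L^2(A)}^{1-\eta}$ for all holomorphic $f$ on $U$ with $|f|\le M$.*

*Proof.* Let $c$ be the constant in (F1). By (F1) and (F2), on a small neighborhood of $A$,
$$|f|\le Ce^{\eta cm}\big(\|f\|_{L^2(A)}+Me^{-cm}\big)\quad\text{for all }m.$$
Take the least $m\ge0$ with $Me^{-cm}\le\|f\|_{L^2(A)}$. If that norm is zero, let $m\to\infty$. ∎

**Lemma 4.** *The set $\Omega$ is open, star-shaped and pseudoconvex, and contains $\mathbb R^K$. The function $u$ is psh, vanishes on $E$, and satisfies $0\le u<1$.*

*Suppose further that $\varepsilon_k\to0$ and that $f_k$ are holomorphic on $\Omega$, with $\sup_E|f_k|\le C$ and $\sup_L|f_k|\le C_L/\varepsilon_k$ for every compact $L\subset\Omega$. Then, for $0<s\le1$, the sequence $\varepsilon_k^sf_k$ is bounded on each compact subset of $\Omega_s$.*

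*Proof.* Openness follows from compactness of $X$. The set is star-shaped because $D(x,t\beta)=D(tx,\beta)$ and $tX\subset X$ for $t\in[0,1]$. The function $|\beta|^2+\max_{x\in X}1/|D(x,\beta)|$ is a continuous psh exhaustion.

Choose ellipses $U_k\supset E_k$ with $\prod_kU_k\subset\Omega$. Let $h_k$ be continuous on $\bar U_k$, harmonic on $U_k\setminus E_k$, zero on $E_k$ and one on $\partial U_k$. The maximum principle, applied one coordinate at a time, gives $u(\beta)\le\sum_kh_k(\beta_k)$ on $\prod_kU_k$. The upper semicontinuous regularization of $u$, which is psh, therefore vanishes on $E$. It is then admissible in the definition of $u$, so it equals $u$. The maximum principle gives $u<1$.

Let $v_k=\log|f_k|/\log(1/\varepsilon_k)$, and let $v$ be the regularization of $\limsup v_k$. Then $v\le1$. By Lemma 3, $v\le\eta$ near $E$ for every $\eta>0$. Hence $v\le u$ by (F3). A compact set $L\subset\Omega_s$ lies in $\Omega_{s'}$ for some $s'<s$, so (F3) gives $\sup_Lv_k\le s$ for all large $k$. ∎

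The next lemma is the form of Zakharyuta's theorem that we need. We include the usual proof by $\bar\partial$-estimates.

**Lemma 5.** *Let $E\subset L\subset\Omega$ with $L$ compact, let $0<s'<s\le1$, and let $\psi$ be holomorphic on $\Omega_s$. Suppose a measure $\nu$ on $E$ satisfies $|\int f\,d\nu|\le B\sup_L|f|$ for all $f$ holomorphic near $L$. Then*
$$\Big|\int\psi\,d\nu\Big|\le C\|\nu\|_1^{1-s'}B^{s'}.$$
*The constant depends on $\psi$ only through a bound on a fixed compact subset of $\Omega_s$.*

*Proof.* Put $\eta=(s-s')/3$. Choose a pseudoconvex open set $V\supset L$ that is relatively compact in $\Omega$. Mollifying $u$ gives a smooth psh function $v$ near $\bar V$ with $u\le v\le1$ and $v<\eta$ on $E$.

Let $\chi$ be smooth, equal to one on $(-\infty,s-2\eta]$ and zero on $[s-\eta,\infty)$. Then $\chi(v)\psi$, extended by zero, is smooth on $V$. Its $\bar\partial$-derivative is bounded and vanishes where $v<s-2\eta$. For $t\ge0$, (F4) gives $w$ such that $f=\chi(v)\psi-w$ is holomorphic on $V$ and
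$$\int_V|w|^2e^{-2tv}\le Ce^{-2t(s-2\eta)}.$$

Thus $\|f\|_{L^2(V)}\le Ce^{t(1-s')}$. On the neighborhood $\{v<\eta\}$ of $E$, the function $\psi-f=w$ is holomorphic and has $L^2$ norm at most $Ce^{-ts'}$. The mean value inequality turns these into uniform bounds on $L$ and $E$, respectively. Therefore
$$\Big|\int\psi\,d\nu\Big|\le C\big(\|\nu\|_1e^{-ts'}+Be^{t(1-s')}\big).$$
We may assume $B\le\|\nu\|_1$. Take $e^t=\|\nu\|_1/B$, or let $t\to\infty$ if $B=0$. ∎

### A.3 Proof of Inversion Bounds

Let $\tilde X\subset\mathbb C^{JK}$ be a bounded, open, convex neighborhood of $X$, so small that $|D|$ is bounded away from zero on $\tilde X\times E$. For a complex measure $\nu$ on $E$, define
$$[\nu]_t=\sup\Big\{\Big|\int\prod_{l=1}^tg_{j_l}(x^l,\beta)\,d\nu(\beta)\Big|:\ x^l\in\tilde X,\ 0\le j_l\le J\Big\}.$$
Since $\sum_jg_j=1$, we have $[\nu]_t\le C[\nu]_T$ for $t\le T$.

If $\nu\in\mathcal M_0$, the integral for the sequence $(0,\dots,0)$ is minus the sum of the coordinates of $P_\nu$. Lemma 3 with $A=X^T$ therefore shows that, for every $\eta\in(0,1)$, we can choose $\tilde X$ such that
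$$[\nu]_T\le C\|\nu\|_1^\eta\|P_\nu\|^{1-\eta}\qquad(\nu\in\mathcal M_0). \tag{A.3}$$

The next three lemmas hold for every such $\tilde X$ and all complex measures $\nu$ on $E$. The first makes quantitative the idea of Fox et al. (2012) to differentiate at the zero menu.

**Lemma 6.** *There is a closed polydisc $\Pi\supset E$, centered at zero, such that $|\int f\,d\nu|\le C[\nu]_1\sup_\Pi|f|$ for all $f$ holomorphic near $\Pi$.*

*Proof.* Write $\lambda(z)=1/(J+e^z)=\sum_m\lambda_mz^m$. Let $|\alpha|=m\ge1$, and pick $k$ with $\alpha_k\ge1$. Since $g_2-g_0=(e^{x_2^\top\beta}-1)/D$, at $x=0$ we have
$$\partial_{x_1}^\alpha g_0=m!\,\lambda_m\beta^\alpha,\qquad\partial_{x_{2k}}\partial_{x_1}^{\alpha-e_k}(g_2-g_0)=(m-1)!\,\lambda_{m-1}\beta^\alpha,$$
where $e_k$ is the $k$th unit vector. Cauchy's estimates on a polydisc around $0$ in $\tilde X$ give
$$\big(|\lambda_m|+|\lambda_{m-1}|\big)\Big|\int\beta^\alpha d\nu\Big|\le C^m[\nu]_1 .$$

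We claim that $|\lambda_m|+|\lambda_{m-1}|\ge c^m$ for all $m\ge1$. The poles of $\lambda$ nearest to zero are $z_0=\log J+i\pi$ and $\bar z_0$, so
$$\lambda_m=(2/J)\operatorname{Re}z_0^{-m-1}+o(|z_0|^{-m}).$$
As $z_0$ is not real, $|\operatorname{Re}w|+|\operatorname{Re}z_0w|\ge c|w|$ for all $w\in\mathbb C$. This proves the claim for large $m$.

It remains to exclude two consecutive zero coefficients. With $t=e^z/(J+e^z)$, we have $\lambda^{(m)}(z)=q_m(t)$, where $q_0=(1-t)/J$ and $q_{m+1}=t(1-t)q_m'$. By induction and Rolle's theorem, $q_m$ has degree $m+1$ and has $m+1$ distinct zeros in $[0,1]$. Its zeros are thus simple, so $q_m$ and $q_{m+1}$ have no common zero in $(0,1)$. The claim follows.

Hence $|\int\beta^\alpha d\nu|\le C^{|\alpha|+1}[\nu]_1$ for every $\alpha$, where $\alpha=0$ follows from $\sum_jg_j=1$. Take $\Pi\supset E$ of radius at least $2C$, and integrate the Taylor series of $f$ term by term. ∎

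**Lemma 7.** *If $T\ge K+1$, there is a compact set $L$ with $E\subset L\subset\Omega$ such that $|\int f\,d\nu|\le C[\nu]_T\sup_L|f|$ for all $f$ holomorphic near $L$.*

*Proof.* We build a reproducing kernel in which $K$ choices supply the denominators and one further choice supplies the numerator.

Let $Z=\{\zeta\in\mathbb C^K:D(x,\zeta)=0\text{ for some }x\in\tilde X\}$. At a zero of $D$ we have $\zeta\ne0$, and hence $\nabla_xD\ne0$. By the implicit function theorem, $Z$ is open, and near each of its points there is a holomorphic map $\zeta\mapsto x(\zeta)\in\tilde X$ with $D(x(\zeta),\zeta)=0$.

The set $Z$ contains all large $\zeta$: take $x_1=\dots=x_J=(i\pi-\log J)\bar\zeta/|\zeta|^2$. Its complement is therefore a compact subset of $\Omega$ that contains $E$. Enclose this complement in a bounded domain $V$ with smooth boundary and $L:=\bar V\subset\Omega$. Then $\partial V\subset Z$. Cover $\partial V$ by the domains of finitely many maps $x^a(\zeta)$ as above, and take a subordinate smooth partition of unity $(\chi_a)$ near $\partial V$.

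The entire functions $H_k(x,\zeta,\beta)=-\int_0^1(\partial_{\beta_k}D)(x,\zeta+t(\beta-\zeta))\,dt$ satisfy
$$\sum_k(\zeta_k-\beta_k)H_k(x,\zeta,\beta)=D(x,\beta)-D(x,\zeta).$$
For $\beta\in E$, set
$$w_k(\zeta,\beta)=\sum_a\chi_a(\zeta)\,H_k(x^a(\zeta),\zeta,\beta)\,g_0(x^a(\zeta),\beta).$$
Since $g_0=1/D$ and $D(x^a(\zeta),\zeta)=0$, we obtain $\sum_kw_k(\zeta_k-\beta_k)=1$. Thus (F5) applies.

The operator $\bar\partial_\zeta$ acts only on the $\chi_a$. The kernel in (F5) is consequently a finite sum of smooth forms in $\zeta$, each multiplied by a function of the form
$$H(\zeta,\beta)\prod_{l=1}^Kg_0(x^{a_l}(\zeta),\beta).$$
Here $H$ is entire in $\beta$ and bounded on $\Pi$, uniformly for $\zeta$ in the support of the form.

The measure $\nu'=\prod_lg_0(x^{a_l}(\zeta),\cdot)\,\nu$ has $[\nu']_1\le[\nu]_{K+1}\le C[\nu]_T$. By Lemma 6 applied to $\nu'$, the $\nu$-integral of each displayed function is at most $C[\nu]_T$ in modulus. Integrating (F5) with respect to $\nu$ completes the proof. ∎

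For the last lemma, let $X=X_1\times X'$, which is automatic if $K=1$. Write $d(p,\zeta)=1+\sum_je^{p_j\zeta}$. Let $\Omega^{(1)}=\mathbb C\setminus Z_1$ and $u^{(1)}$ be the domain and the extremal function of the one-attribute model with supports $X_1$ and $E_1$.

**Lemma 8.** *Let $m\in\{0,1\}$, with $m=0$ if $K=1$. There is a compact set $L$ with $E_1\subset L\subset\Omega^{(1)}$ such that, for all $f$ holomorphic near $L$,*
$$\Big|\int f(\beta_1)\beta_2^m\,d\nu\Big|\le C[\nu]_1\sup_L|f|.$$

*Proof.* Call a holomorphic function that depends on $\nu$ *controlled* on an open set if it is bounded by $C[\nu]_1$ on each compact subset. Derivatives of controlled functions are controlled. The Cauchy transform
$$S(\zeta)=\int\frac{\beta_2^m}{\zeta-\beta_1}\,d\nu(\beta)$$
is holomorphic off $E_1$. By Lemma 6, it is controlled on $\{|\zeta|>\rho_0\}$, where $\rho_0$ is the radius of $\Pi$.

Let $U=\{p\in\mathbb C^J:(p,0)\in\tilde X\}$ and $Z=\{\zeta:d(p,\zeta)=0\text{ for some }p\in U\}$. As in Lemma 7, $Z$ is open, contains $Z_1$ and all large $\zeta$, and misses $E_1$. Since $U$ is convex and contains zero, $tZ\subset Z$ for $t\ge1$. Hence $Z$ is connected. We show that $S$ is controlled on all of $Z$.

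*Step 1: generic prices.* Call $p$ *generic* if it is not a complex multiple of an integer vector and all zeros of $d(p,\cdot)$ are simple. The first requirement fails only on a null set, because $J\ge2$. The second fails exactly at the critical values of the projection $(p,\zeta)\mapsto p$ on the manifold $\{d=0\}$. These form a null set by Sard's theorem. Generic vectors are thus dense. They are also invariant under nonzero complex scaling.

Fix $\zeta^\circ\in Z$, with $d(p,\zeta^\circ)=0$ and $p\in U$. A generic $p'$ close to $p$ has a zero $\zeta'$ close to $\zeta^\circ$, by Hurwitz's theorem. Then $p^\circ=p'\zeta'/\zeta^\circ$ is generic, lies in $U$, and satisfies $d(p^\circ,\zeta^\circ)=0$.

*Step 2: a functional relation.* Choose $\rho>\max(\rho_0,|\zeta^\circ|)$ such that $d(p^\circ,\cdot)$ has no zero on $|\zeta|=\rho$. For $p$ in a small ball around $p^\circ$, the zeros inside this circle are distinct holomorphic functions $\zeta_0(p),\dots,\zeta_M(p)$, with $\zeta_0(p^\circ)=\zeta^\circ$.

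Let $k=1/d$ if $m=0$, and $k=-e^{p_1\zeta}/d^2$ if $m=1$. Then $\beta_2^mk(p,\beta_1)=\partial_{x_{12}}^mg_0((p,0),\beta)$, so the $\nu$-integral $\Phi(p)$ of this function is controlled on $U$. The residue theorem gives
$$\frac1{2\pi i}\oint_{|\zeta|=\rho}k(p,\zeta)S(\zeta)\,d\zeta-\Phi(p)=\sum_{a=0}^M\sum_{l=0}^mc_{al}(p)\,S^{(l)}(\zeta_a(p)). \tag{A.4}$$
The coefficients $c_{al}$ are holomorphic and do not depend on $\nu$, and $c_{0m}(p^\circ)\neq0$. The left side is controlled near $p^\circ$, so the right side is too.

*Step 3: elimination.* We remove the terms with $a\ge1$ by Abel's method for functional equations (see Pereira and Pirio, 2015).

The gradient of $\zeta_a$ is a nonzero multiple of $(e^{p_j\zeta_a})_j$, a vector whose entries sum to $-1$. If the gradients of $\zeta_a$ and $\zeta_0$ were parallel at $p^\circ$, the two vectors would coincide. Then $(\zeta_a-\zeta_0)p^\circ\in2\pi i\mathbb Z^J$, contrary to genericity. So for each $a\ge1$ there is a holomorphic vector field $Y_a$ near $p^\circ$ with $Y_a\zeta_a=0$ and $Y_a\zeta_0=1$.

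Take a term $c(p)S^{(l)}(\zeta_a(p))$ with $a\ge1$ and $c\not\equiv0$. Apply the operator $h\mapsto c\,Y_ah-(Y_ac)h$ to the whole sum. The result is a controlled sum of the same form, with these changes:

- The chosen term disappears, and no new derivative of $S$ at $\zeta_a$ appears.
- Zeros that were eliminated earlier do not reappear.
- The highest derivative at $\zeta_0$ rises by one order, and its coefficient is multiplied by $c$.

We eliminate $\zeta_M,\dots,\zeta_1$ in turn. After finitely many steps, we obtain a controlled expression $\sum_{l\le q}b_l(p)S^{(l)}(\zeta_0(p))$ with $b_q\not\equiv0$ and coefficients independent of $\nu$.

*Step 4: propagation.* Restrict $p$ to a complex line through $p^\circ$ on which $b_q\not\equiv0$ and $\zeta_0$ is a local coordinate. This gives a linear differential equation for $S$, with controlled right side, on a disc $B\subset Z$ centered at $\zeta^\circ$. After shrinking $B$, the leading coefficient vanishes at most at $\zeta^\circ$.

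Suppose $S$ is controlled on some nonempty open subset of $B$. Gronwall's inequality along paths shows that $S$ is controlled on $B\setminus\{\zeta^\circ\}$. Since $S$ is holomorphic on $B$, the maximum principle extends this to $B$. The set of points near which $S$ is controlled is therefore open, nonempty and closed in $Z$. It equals $Z$.

Finally, $\mathbb C\setminus Z$ is a compact subset of $\Omega^{(1)}$ that contains $E_1$. Let $L\subset\Omega^{(1)}$ be a compact neighborhood of it. Choose a cycle $\Gamma$ in $Z\cap\operatorname{int}L$ for which Cauchy's formula holds on $\mathbb C\setminus Z$ for all functions holomorphic on $\operatorname{int}L$. Then
$$\int f(\beta_1)\beta_2^m\,d\nu=\frac1{2\pi i}\oint_\Gamma f(\zeta)S(\zeta)\,d\zeta,$$
which gives the bound. ∎

### A.4 Proof of Rates

**Proof of Theorem 1.** Part 3 follows from Lemma 2 and $\omega(\delta_N)\le C(\log N)^{(K+1)/2}\omega(N^{-1/2})$.

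Next, suppose $\omega(\varepsilon)=O(\varepsilon^b)$ with $0<b\le1$. Take $\varepsilon_k=e^{-k}$ and the functions $f_\varepsilon$ of Lemma 2. Lemma 4 applies to $\varepsilon_k^{-b}(f_{\varepsilon_{k+1}}-f_{\varepsilon_k})$. For $s<b$, it gives
$$|f_{\varepsilon_{k+1}}-f_{\varepsilon_k}|\le Ce^{-k(b-s)}$$
on each compact subset of $\Omega_s$. Thus $f_{\varepsilon_k}$ converges on $\Omega_s$ to a holomorphic extension of $\psi$. This proves $a(\psi)\le\ell(\psi)/2$. It also shows that $a(\psi)>0$ requires real analyticity.

The remaining claims follow from Lemma 2 once we establish, for suitable $s'$,
$$\Big|\int\psi\,d\nu\Big|\le C\|\nu\|_1^{1-s'}\|P_\nu\|^{s'}\qquad(\nu\in\mathcal M_0). \tag{A.5}$$

(a) Suppose CPL holds and $\psi$ is holomorphic on $\Omega_s$. Lemma 7, or Lemma 8 with $m=0$, verifies the hypothesis of Lemma 5 with $B=C[\nu]_T$. Since $\eta$ in (A.3) is arbitrary, (A.5) holds for every $s'\in(0,s)$. The constant is uniform over any family of level $s$.

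(b) If $\psi$ is entire, Lemma 6 and (A.3) give (A.5) for every $s'\in(0,1)$.

(c) If $\psi$ is real analytic, approximate it by polynomials using (F1). Then (F2) and Lemma 6 give
$$\Big|\int\psi\,d\nu\Big|\le Ce^{-cm}\|\nu\|_1+C^{m+1}[\nu]_1\quad\text{for all }m.$$
Optimizing over $m$ and using (A.3) gives (A.5) for all sufficiently small $s'>0$. ∎

**Proof of Corollary 1.** Given the menus, the first term of $H$ bounds the bias of the center of the interval. Each $w_i^\top y_i$ lies in $[-|w_i|,|w_i|]$, so Hoeffding's inequality gives the coverage.

For the length, repeat the proof of part 2 of Lemma 2 with $\|\cdot\|_N$ in place of $\|\cdot\|$ and with $\varepsilon=N^{-1/2}$. It bounds $H$ by a constant times the corresponding sample modulus. By (A.1), that modulus is at most $\omega(C\delta_N)$. Now use part 1 of Lemma 2. ∎

**Proof of Theorem 2.** *Parts 1 and 3.* Let $f_0$ be the true density, let $\hat f$ be the histogram with cell masses $\hat\theta$, and put $\varphi=\hat f-f_0$. Then
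$$R|\hat\theta|^2=\operatorname{vol}(E)\|\hat f\|_2^2,\qquad R|\theta^*|^2\le\operatorname{vol}(E)\|f_0\|_2^2,\qquad\|P_\varphi-P_{\hat F-F_0}\|\le C/n.$$
Write $\Lambda=\|P_\varphi\|^2+\mu\|\varphi\|_2^2$. On the event of Lemma 1, we combine (A.2) with (A.5) for $\psi=f_0$ and any $s'\in(0,s)$. This gives
$$\Lambda\le C\delta_N^2+C\mu\Big|\int f_0\varphi\Big|\le C\delta_N^2+C\mu^{(1+s')/2}\Lambda^{1/2}.$$
Hence $\|\varphi\|_2^2\le C(\delta_N^2/\mu+\mu^{s'})$.

The value $\hat F(\beta)$ is the integral of $\hat f$ over a union of cells. This union differs from $\{b\in E:b\le\beta\}$ by a set of volume $O(1/n)$. Therefore $\sup|\hat F-F_0|\le C\|\varphi\|_2+C/n$. The complementary event contributes at most $1/N$ to the expected error. Letting $s'\uparrow s$ proves (2).

*Part 2.* On mean-zero functions in $L^2(E)$, the operator $\varphi\mapsto P_\varphi$ is compact. It is injective by (A.3) and Lemma 6. It therefore has singular values $\varepsilon_k\downarrow0$, with singular functions satisfying
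$$\varepsilon_k^2\varphi_k(\beta)=\langle P_{\varphi_k},G(\cdot,\beta)-\bar G\rangle,$$
where $\bar G$ is the average of $G(\cdot,\beta)$ over $E$.

Normalize $\sup_E|\varphi_k|=1$. Then $\|P_{\varphi_k}\|\le C\varepsilon_k$, and the display extends $\varphi_k$ to $\Omega$ with $\sup_L|\varphi_k|\le C_L/\varepsilon_k$. By Lemma 4, the uniform density and the densities $(1+\varepsilon_k^s\varphi_k)/\operatorname{vol}(E)$, for large $k$, form a family of level $s$.

Let $\Phi_k(\beta)=\int_{b\in E,\,b\le\beta}\varphi_k(b)\,db$. This function extends holomorphically to a fixed product of ellipses around $E$, where it is $O(1/\varepsilon_k)$. Since $\varphi_k=\partial_1\cdots\partial_K\Phi_k$, Lemma 3 and Cauchy's estimates give $1\le C\varepsilon_k^{-\eta}(\sup_E|\Phi_k|)^{1-\eta}$ for every $\eta\in(0,1)$. The $k$th distribution function thus differs from the uniform one by $\varepsilon_k^{s+o(1)}$ in the supremum norm.

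At $N=\lceil\varepsilon_k^{-2-2s}\rceil$, the two sample laws have bounded Kullback–Leibler divergence. Le Cam's bound gives risk at least $N^{-s/(2+2s)-o(1)}$ along these sample sizes. ∎

**Proof of Theorem 3.** Let $Q$ be the cube in the statement, and define
$$\Gamma(\beta)=\langle y-P_{\hat F},\,G(\cdot,\beta)-P_{\hat F}\rangle_N .$$
By the first-order conditions of (1) with $\mu=0$, $\Gamma$ vanishes at every atom of $\hat F$. We find a subcube of $Q$ on which $\Gamma$ has no zero.

Take $m$ and $\mathcal W$ from the proof of Lemma 1. They do not depend on the grid. Let $\mathcal V$ consist of the functions $P_\varphi$, where $\varphi$ is a polynomial of degree at most $m+2$ on $Q$, vanishes outside $Q$, and has integral zero. Apply Lemma 6 with $f$ equal to this polynomial and $\nu=\varphi$. Together with (F2) and (A.3) for $\eta=1/2$, this gives
$$\|\varphi\|_2^2\le C^m\|\varphi\|_2^{3/2}\|P_\varphi\|^{1/2},\qquad\text{and so}\qquad\|\varphi\|_2\le N^{C_1}\|P_\varphi\|.$$
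In particular, $\dim\mathcal V=\binom{m+2+K}{K}-1>\dim\mathcal W$.

Using (A.3) again with small $\eta$, we obtain $\sup|h|\le CN^{1/8}\|h\|$ for $h\in\mathcal V$. The entries of the sample Gram matrix of an orthonormal basis of $\mathcal V$ thus have variance $O(N^{-3/4})$. Since $\dim\mathcal V=O((\log N)^K)$, we have $\|h\|\le2\|h\|_N$ on $\mathcal V$ with probability tending to one.

On this event, use the menus alone to choose $h=P_\varphi\in\mathcal V$ with $\|h\|_N=1$ that is orthogonal to $\mathcal W$ for $\langle\cdot,\cdot\rangle_N$. Given the menus, $\sqrt N\langle\xi,h\rangle_N$ is a sum of independent centered terms of size $O(N^{-3/8})$. Its variance is at least $c$, because every choice sequence, including the omitted one, has probability bounded away from zero. By the Berry–Esseen theorem, $|\langle\xi,h\rangle_N|\ge2/N$ with probability tending to one.

The function $P_{\hat F-F_0}$ is within $O(N^{-2})$ of $\mathcal W$. Therefore
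$$\Big|\int\Gamma\varphi\Big|=\big|\langle\xi-P_{\hat F-F_0},h\rangle_N\big|\ge1/N,$$
and hence $\sup_Q|\Gamma|\ge N^{-C_2}$.

The function $\Gamma$ is holomorphic and bounded by $C$ on a fixed neighborhood of $Q$. By (F1), it is within $N^{-C_2}/4$ on $Q$ of a polynomial $q$ of degree $O(\log N)$. By the gradient bound in (F2),
$$|q|\ge\tfrac12\sup_Q|q|\ge\tfrac38N^{-C_2}$$
on a subcube of side $c(\log N)^{-2}$. On this subcube, $\Gamma$ has no zero.

The subcube has $\hat F$-mass zero and $F_0$-mass at least $c(\log N)^{-2K}$. The mass of a half-open cube is a signed sum of $2^K$ values of the distribution function, which proves the claim. ∎

The results of Section 4 use a lower bound that holds along all sample sizes.

**Lemma 9.** *Let $\psi=A/B$, where $A$ and $B$ are holomorphic on $\Omega$ and $B$ has no zero on $E$. If $B(\beta)=0\ne A(\beta)$ at some $\beta\in\Omega$, then $\mathcal R_N(\psi)\ge N^{-u(\beta)/2-o(1)}$.*

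*Proof.* Otherwise, by Lemma 2, $\omega(\varepsilon_k)\le\varepsilon_k^b$ for some $b\in(u(\beta),1]$ and some sequence $\varepsilon_k\to0$. Lemma 4 then applies to $\varepsilon_k^{-b}(A-Bf_{\varepsilon_k})$. For $u(\beta)<s<b$, it shows that $\varepsilon_k^{s-b}A(\beta)$ is bounded, which is false. ∎

**Proof of Theorem 4.** The function $\psi$ is real analytic, so $a(\psi)>0$. Lemma 9 at $\beta=(0,1,0,\dots,0)$ gives $a(\psi)\le u(\beta)/2<1/2$.

Now let supports be products. The domain $\Omega^{(1)}$ is simply connected and differs from $\mathbb C$. Hence $u^{(1)}$ is the harmonic measure of $\partial\Omega^{(1)}$ in $\Omega^{(1)}\setminus E_1$, and Kakutani's representation gives $u^{(1)}(0)=\gamma\in(0,1)$.

For the upper bound, note that $1/\zeta$ is holomorphic on $\{u^{(1)}<\gamma\}$. Apply Lemma 5 in the one-attribute model to the image of $\beta_2\,d\nu$ under $\beta\mapsto\beta_1$. Its hypothesis holds with $B=C[\nu]_1$, by Lemma 8 with $m=1$. Together with (A.3), this yields (A.5) for every $s'\in(0,\gamma)$. Thus $\mathcal R_N(\psi)\le N^{-\gamma/2+o(1)}$.

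For the lower bound, note that $\Omega^{(1)}\times\{0\}\subset\Omega$ and $E_1\times\{0\}\subset E$. The function $\zeta\mapsto u(\zeta,0,\dots,0)$ is therefore admissible in the definition of $u^{(1)}$, so $u(0)\le\gamma$. Apply Lemma 9 at $(0,t,0,\dots,0)$ with $t\ne0$, and let $t\to0$. Upper semicontinuity of $u$ gives $\mathcal R_N(\psi)\ge N^{-\gamma/2-o(1)}$. ∎

**Proof of Corollary 2.** In part 1, $\psi$ is holomorphic on $\{u<\ell^*\}$, so Theorem 1 gives the upper bound. If $D(x^*,\cdot)$ has zeros in $\Omega$, the lower bound follows from Lemma 9 with $A=\exp(x_j^{*\top}\beta)$ and $B=D(x^*,\beta)$. Otherwise it follows from $\omega(\varepsilon)\ge c\varepsilon$.

In part 2, both logarithms are holomorphic on the star-shaped domain $\Omega$. Theorem 1 gives $a(\psi)>0$, and Lemma 9 with $B=\beta_1$ gives $a(\psi)<1/2$. ∎
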